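\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathcal C}
\def\SC{\underline{\mathcal C}}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\def\SHom{\underline{\mathrm{Hom}}}
\def\SEnd{\underline{\mathrm{End}}}
\def\Coker{\mathrm{Coker}\,}
\def\EX{\mathrm{EX}(\mathcal C)}
\def\AR{\mathrm{AR}(\mathcal C)}
\def\pa{\mathrm{par}}
\def\n{\mathfrak n}
\def\Z{\mathbb Z}
\def\CC{\mathbb C}

\begin{document}

\title{Auslander--Reiten translation and tame Gorenstein rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over a tame Gorenstein order with an isolated singularity, the dimensions of the stable Hom spaces satisfy a Cauchy--Schwarz inequality. It forces every orbit of the Auslander--Reiten translation to grow at most linearly. For self-injective algebras this establishes Rickard's wildness criterion with no hypothesis on cohomology. For commutative rings it leads to the classification of the tame Gorenstein isolated singularities over $\CC$ in all dimensions at least three: apart from those of finite type, they are the hypersurfaces $T_{pqr}$.
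\end{abstract}

\maketitle

\section{Introduction}

In this paper $k$ is an algebraically closed field, $T=k[[t_1,\dots,t_d]]$ with $d\ge 0$, and $\Lambda$ is a Gorenstein $T$-order. This means that $\Lambda$ is a $T$-algebra, free of finite rank over $T$, and that $\Hom_T(\Lambda,T)$ is a projective $\Lambda$-module. Let $\C$ be the category of Cohen--Macaulay $\Lambda$-modules, that is, of those which are free of finite rank over $T$. We write $|M|$ for this rank and $\SC$ for the stable category. We always assume that $\Lambda$ is an isolated singularity, so that
$$
[M,N]=\dim_k\SHom_\Lambda(M,N)
$$
is finite for all $M,N\in\C$. Then $\C$ has Auslander--Reiten (AR) sequences, and $\tau$ denotes the AR translation. The main examples are the complete Gorenstein local rings with coefficient field $k$ and an isolated singularity, and, for $d=0$, all finite-dimensional self-injective algebras.

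In the free abelian group on the indecomposable objects of $\C$, let $\EX$ be the subgroup of relations given by short exact sequences, and $\AR$ the subgroup generated by those given by AR sequences. The two agree in finite representation type \cite{B81,AR86,Y90}. Hiramatsu \cite{Hi16} proved the converse for Gorenstein rings, using the numbers $[M,N]$ and the Cohen--Macaulay approximation of the residue field; see also \cite{Ko16,E18}. Thus AR theory recognizes finite type. The Gorenstein rings in question are known.

\begin{theorem}\cite{He78,BGS87,Kn87}\label{finite}
A complete Gorenstein local ring of positive dimension with coefficient field $\CC$ has finite representation type if and only if it is regular or a simple hypersurface singularity.
\end{theorem}

Our subject is the next boundary, between tame and wild type. We show that the same numbers $[M,N]$ give a strong necessary condition for tameness, and we deduce the tame counterpart of Theorem \ref{finite}.

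A \emph{family} over a variety $B$ is a collection $(M_b)_{b\in B}$ in $\C$ such that, for every ideal $I\subset\Lambda$ of finite codimension, the modules $M_b/IM_b$ are the fibres of a $\Lambda\otimes_k\mathcal O_B$-module which is coherent over $\mathcal O_B$. This includes the families of \cite{D80,DG93,DGK03}. We call $\Lambda$ \emph{tame} if, for each $n$, the indecomposable modules of rank at most $n$ occur in finitely many families over varieties of dimension at most one. In particular finite type counts as tame.

Let $\pa(n)$ be the least $p\le\infty$ such that all modules in $\C$ of rank at most $n$ occur in finitely many families over varieties of dimension at most $p$. Taking direct sums, one sees that $\pa(n)\le n$ if $\Lambda$ is tame. We call $\Lambda$ \emph{geometrically wild} if $\pa(n)\ge cn^2$ for some $c>0$ and all large $n$.

\begin{theorem}\label{main}
Suppose that $\Lambda$ is not geometrically wild; for instance, suppose that it is tame. Then
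$$
\bigl([\tau M,N]-[M,N]\bigr)^2\le 4\,[M,M]\,[N,N]\qquad\text{for all }M,N\in\C .
$$
Moreover, for each indecomposable non-projective $M\in\C$ there is a constant $C$ with $|\tau^nM|\le C(1+|n|)$ for all $n\in\Z$.
\end{theorem}

The constant $4$ is optimal (Remark \ref{sharp}). For tame algebras, Crawley-Boevey \cite{CB88} proved that $\tau$ fixes almost all indecomposable modules of each dimension; see \cite{CCWX26} for the converse. In the self-injective case Theorem \ref{main} constrains the remaining modules as well.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(1)] A finite-dimensional self-injective algebra is wild if it has a finite-dimensional module $M$ for which $(\dim_k\Omega^nM)/n$ is unbounded. In particular it is wild if it has a module of complexity at least three.
\item[(2)] If $\Lambda$ is tame, then the tree class of every component of its stable AR quiver is a Dynkin diagram, a Euclidean diagram, $A_\infty$, $A_\infty^\infty$ or $D_\infty$.
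\end{itemize}
\end{corollary}

The criterion in (1) was stated by Rickard \cite{Ri90}, but his argument has a gap, pointed out by Farnsteiner \cite{F07}. It was afterwards proved for finite group schemes \cite{F07} and under finite generation hypotheses on cohomology \cite{BS10,FW11}. We know of no earlier proof in general. Part (2) is an analogue of Webb's theorem \cite{W82}. For self-injective algebras it also follows from (1) and the work of Kerner--Zacharia \cite{KZ11}.

A hypersurface of type $T_{pqr}$ and dimension $d\ge2$ is an isolated singularity defined by
$$
x^p+y^q+z^r+\lambda xyz+w_1^2+\dots+w_{d-2}^2,\qquad \tfrac1p+\tfrac1q+\tfrac1r\le1,
$$
where $\lambda\ne0$ if the inequality is strict.

\begin{theorem}\label{class}
Let $R$ be a complete Gorenstein local ring with coefficient field $\CC$, with an isolated singularity, and of dimension $d\ge3$. The following are equivalent.
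\begin{itemize}
\item[(1)] $R$ is tame.
\item[(2)] $R$ is not geometrically wild.
\item[(3)] $R$ is regular, a simple hypersurface singularity, or a hypersurface of type $T_{pqr}$.
\end{itemize}
\end{theorem}

The tameness of $T_{pqr}$ is due to Drozd--Greuel--Kashuba \cite{DGK03}; what we prove is that there are no other examples. Earlier classifications cover curves \cite{DG93}, minimally elliptic surfaces \cite{DGK03}, and graded modules over reduced projective varieties \cite{FP21}. Crabbe--Leuschke \cite{CL11} proved that hypersurfaces of dimension at least two and multiplicity at least four are wild. The bound $d\ge3$ cannot be lowered, since cusp surface singularities are tame and have unbounded embedding dimension \cite{DGK03}. For the rings which are not hypersurfaces we prove quadratic growth of the number of parameters, and we do not construct a representation embedding.

Returning to Grothendieck groups, we obtain the following complement to \cite{Hi16}.

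\begin{corollary}\label{rank}
For $R$ as in Theorem \ref{class}, the group $\EX/\AR$ is either zero or of uncountable rank.
\end{corollary}

Deducing inequalities from tameness by counting parameters is a classical method; see \cite{P91,Ri90}. The point here is Proposition \ref{count}. It bounds the set of extensions with a given middle term by stable Hom spaces alone, and AR duality turns that bound into a comparison between $M$ and $\tau M$.

\section{Proof of Theorem \ref{main}}

The category $\SC$ is triangulated, with shift $[1]=\Omega^{-1}$ and $\SHom(Z,U[1])=\Ext^1_\Lambda(Z,U)$. The translation $\tau$ is an autoequivalence of $\SC$, and there is a natural isomorphism
\begin{equation}\label{duality}
\SHom(Z,U[1])\cong \Hom_k\bigl(\SHom(U,\tau Z),k\bigr).
\end{equation}
For these facts see \cite{A78}, or \cite[Chapter 3]{Y90} in the commutative case.

All our lower bounds for $\pa(n)$ come from one lemma.

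\begin{lemma}\label{key}
Let $I\subset\Lambda$ be an ideal of finite codimension, and let $b\mapsto L_b$ be a morphism from a variety $B$ to the variety of $\Lambda/I$-module structures on $k^l$. Assume the following for every $b\in B$.
\begin{itemize}
\item[(a)] $L_b$ is a direct summand of $M/IM$ for some $M\in\C$ with $|M|\le n$.
\item[(b)] The set $\{b'\in B\mid L_{b'}\cong L_b\}$ has dimension at most $s$.
\end{itemize}
Then $\pa(n)\ge\dim B-s$.
\end{lemma}

\begin{proof}
Suppose that all modules of rank at most $n$ occur in a family $(M_c)$ over a finite disjoint union $B'$ of varieties of dimension at most $p$. After stratifying $B'$, we may assume that the $M_c/IM_c$ are the fibres of a trivial vector bundle on each piece. Put
$$
Y=\{(b,c)\in B\times B'\mid L_b\text{ is a direct summand of }M_c/IM_c\}.
$$
This set is constructible, being the image of the variety of all $(b,c,u,v)$, where $u:L_b\to M_c/IM_c$ and $v:M_c/IM_c\to L_b$ are $\Lambda$-linear and $vu=1$. By (a), $Y$ maps onto $B$. By the Krull--Schmidt theorem, each fibre of $Y\to B'$ is a finite union of sets as in (b). Hence $\dim B\le\dim Y\le p+s$.
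\end{proof}

\begin{lemma}\label{inj}
Given $U,Z\in\C$, there is $N\ge1$ such that the ideal $I=(t_1^N,\dots,t_d^N)\Lambda$ has the following property. For every extension $E$ of $Z$ by $U$, the natural map $\Ext^1_\Lambda(E,E)\to\Ext^1_\Lambda(E,E/IE)$ is injective.
\end{lemma}

\begin{proof}
For any module $W$, the groups $\Ext^1_\Lambda(Z,W)$ and $\Ext^1_\Lambda(U,W)$ are modules over the finite-dimensional algebras $\SEnd(Z)$ and $\SEnd(U)$. So there is $N$, independent of $E$ and $W$, such that every $t_i^N$ annihilates $\Ext^1_\Lambda(E,W)$. Put $E_i=E/(t_1^N,\dots,t_i^N)E$. The exact sequence
$$
0\to E_{i-1}\xrightarrow{t_i^N}E_{i-1}\to E_i\to0
$$
shows that $\Ext^1_\Lambda(E,E_{i-1})\to\Ext^1_\Lambda(E,E_i)$ is injective for $1\le i\le d$.
\end{proof}

\begin{proposition}\label{count}
Let $U,Z\in\C$ and put $\delta=[U,\tau Z]-[U,Z]$. Let $\alpha$ and $\beta$ be the dimensions of the images of $\SEnd(\tau Z)$ and $\SEnd(U)$ in the algebra of linear operators on $\SHom(U,\tau Z)$. Then
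\begin{equation}\label{quadratic}
\pa\bigl(a|U|+b|Z|\bigr)\ge ab\,\delta-a^2\beta-b^2\alpha\qquad\text{for all }a,b\ge1 .
\end{equation}
In particular $\Lambda$ is geometrically wild if $\delta>2\sqrt{\alpha\beta}$.
\end{proposition}

\begin{proof}
Replacing $U,Z$ by $U^a,Z^b$ multiplies $\delta,\alpha,\beta$ by $ab,b^2,a^2$. So it is enough to prove (\ref{quadratic}) for $a=b=1$.

Let $B$ be the affine space $\Ext^1_\Lambda(Z,U)$. By (\ref{duality}) it has dimension $[U,\tau Z]$, and the images of $\SEnd(Z)$ and $\SEnd(U)$ in $\End_k(B)$ have dimensions $\alpha$ and $\beta$. For $e\in B$ let
$$
U\xrightarrow{\iota}E_e\xrightarrow{\pi}Z\xrightarrow{e}U[1]
$$
be the corresponding triangle, and define
$$
\kappa_e:B\to\Ext^1_\Lambda(E_e,E_e),\qquad \kappa_e(v)=\iota[1]\circ v\circ\pi .
$$

\emph{Step 1: $\dim\ker\kappa_e\le\alpha+\beta+[U,Z]$ for all $e$.}
The map $\kappa_e$ is the composite
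$$
\SHom(Z,U[1])\to\SHom(Z,E_e[1])\to\SHom(E_e,E_e[1]).
$$
The first arrow has kernel $e\circ\SEnd(Z)$, of dimension at most $\alpha$. The second has kernel $\{h[1]\circ e\mid h\in\SHom(U,E_e)\}$. By the exact sequence
$$
\SEnd(U)\to\SHom(U,E_e)\to\SHom(U,Z),
$$
the maps $h=\iota u$ with $u\in\SEnd(U)$ form a subspace of codimension at most $[U,Z]$. They contribute the elements $\iota[1]\circ u[1]\circ e$, which form a space of dimension at most $\beta$. This proves the claim.

\emph{Step 2: the family of extensions.}
Since $Z$ is free over $T$, each $e\in B$ is represented by a $T$-linear derivation $D_e:\Lambda\to\Hom_T(Z,U)$. Choose $D_e$ to depend $k$-linearly on $e$. Then $E_e$ is the $T$-module $U\oplus Z$ on which $\lambda\in\Lambda$ acts by
$$
\begin{pmatrix}\lambda&D_e(\lambda)\\0&\lambda\end{pmatrix}.
$$
Take $I$ as in Lemma \ref{inj}. Then $e\mapsto L_e=E_e/IE_e$ is a morphism $\varphi$ from $B$ to a variety of $\Lambda/I$-modules.

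The differential of $\varphi$ at $e$ sends $v\in B$ to the reduction modulo $I$ of the derivation $\lambda\mapsto\iota D_v(\lambda)\pi$. Before reduction, this derivation represents $\kappa_e(v)$. Let $O$ be the orbit of $L_e$ under change of basis. The stabilizer of $L_e$ is open in the vector space $\End_\Lambda(L_e)$, hence smooth, so the tangent space of $O$ at $L_e$ consists of the inner derivations.

Suppose that $v$ is tangent to $\varphi^{-1}(O)$ at $e$. Then the self-extension $\kappa_e(v)$ of $E_e$ splits modulo $I$, so its image in $\Ext^1_\Lambda(E_e,E_e/IE_e)$ is zero. By Lemma \ref{inj} we get $\kappa_e(v)=0$. This applies at every point of $\varphi^{-1}(O)$, and Step 1 gives
\begin{equation}\label{fibre}
\dim\varphi^{-1}(O)\le\alpha+\beta+[U,Z].
\end{equation}
Lemma \ref{key} now yields $\pa(|U|+|Z|)\ge\delta-\alpha-\beta$, which proves (\ref{quadratic}).

If $\delta>2\sqrt{\alpha\beta}$, then the right side of (\ref{quadratic}) is positive for some positive integers $a,b$. Applying (\ref{quadratic}) to $(ma,mb)$ gives $\pa\bigl(m(a|U|+b|Z|)\bigr)\ge m^2$ for all $m$. Since $\pa$ is non-decreasing, $\Lambda$ is geometrically wild.
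\end{proof}

The next statement is a quantitative form of \cite[Lemma 2.1]{Hi16}.

\begin{lemma}\label{size}
There is $X\in\C$ such that $|M|\le|\Lambda|\cdot[M,X]$ for every $M\in\C$ without nonzero projective summands.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobson radical of $\Lambda$, and let $X\to\Lambda/J$ be a Cohen--Macaulay approximation \cite{AB89}. Then $\Hom_\Lambda(M,X)\to\Hom_\Lambda(M,\Lambda/J)$ is surjective. Any map from $M$ to a projective module $P$ has image in $JP$, so this surjection factors through $\SHom(M,X)$. Hence $[M,X]\ge\dim_kM/JM$. As $M$ is generated by $\dim_kM/JM$ elements, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\alpha\le[Z,Z]$ and $\beta\le[U,U]$, Proposition \ref{count} gives
\begin{equation}\label{oneside}
[U,\tau Z]-[U,Z]\le2\sqrt{[U,U][Z,Z]}\qquad\text{for all }U,Z\in\C .
\end{equation}
For $(U,Z)=(\tau M,N)$ the left side is $[M,N]-[\tau M,N]$. For $(U,Z)=(\Omega N,\tau M)$ it is $[\tau M,N]-[M,N]$, by (\ref{duality}). In both cases the right side is $2\sqrt{[M,M][N,N]}$. This proves the inequality.

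Apply it to the pairs $(\tau^jM,X)$, with $X$ as in Lemma \ref{size}. Since $[\tau^jM,\tau^jM]=[M,M]$, we obtain
$$
|\tau^nM|\le|\Lambda|\Bigl([M,X]+2|n|\sqrt{[M,M][X,X]}\Bigr)\qquad(n\in\Z).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) By Drozd's dichotomy \cite{D80,CB88}, an algebra which is not wild is tame. For a self-injective algebra we have $\tau\cong\Omega^2\nu$, where the Nakayama functor $\nu$ is an autoequivalence of the module category. So $\tau^nM$ and $\Omega^{2n}M$ have the same length. Theorem \ref{main}, applied to the indecomposable summands of $M$ and $\Omega M$, gives $\dim_k\Omega^nM=O(n)$.

(2) For vertices $M,N$ of the stable AR quiver, let $a(M,N)$ be the multiplicity of $N$ in the middle term of the AR sequence starting at $M$. As $k$ is algebraically closed, $a(M,N)=a(N,\tau^{-1}M)$. We recall the definition of the tree class \cite{Rie80}. Fix a vertex $M_0$. The vertices of the tree are the paths $x=(M_0\to\dots\to M_j)$ with $M_{i+1}\not\cong\tau^{-1}M_{i-1}$ for $0<i<j$. Such a path is joined to its extension $y=(M_0\to\dots\to M_{j+1})$ by $a_{xy}=a_{yx}=a(M_j,M_{j+1})$ edges.

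For $0<z<1$ put
$$
v(x)=\sum_{n\in\Z}z^{|n+j/2|}\,|\tau^{-n}M_j| .
$$
This converges by Theorem \ref{main}. Consider the middle term of the AR sequence starting at $\tau^{-n}M_j$. Its non-projective summands are the modules $\tau^{-n}M_{j+1}$ and, if $j>0$, the module $\tau^{-n-1}M_{j-1}$. They correspond to the neighbours $y$ of $x$ and have multiplicities $a_{xy}$. Each of them has weight $z^{|n+(j+1)/2|}$ in $v(y)$. Since rank is additive,
$$
\sum_ya_{xy}v(y)\le\sum_nz^{|n+(j+1)/2|}\bigl(|\tau^{-n}M_j|+|\tau^{-n-1}M_j|\bigr)\le(z^{1/2}+z^{-1/2})\,v(x).
$$
As $v$ is positive, every finite subgraph of the tree has spectral radius at most $z^{1/2}+z^{-1/2}$. Letting $z\to1$, it is at most $2$. The finite connected graphs with this property are the Dynkin and Euclidean diagrams \cite{Sm70}. An infinite tree all of whose finite subtrees are of this kind is $A_\infty$, $A_\infty^\infty$ or $D_\infty$.
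\end{proof}

\begin{remark}\label{sharp}
Let $S,S'$ be simple modules over a tame symmetric algebra. Theorem \ref{main} with $M=\Omega^nS$ and $N=S'$ gives
$$
\bigl|\dim_k\Ext^{n+2}(S,S')-\dim_k\Ext^n(S,S')\bigr|\le2\qquad(n\ge1).
$$
Equality holds for the tame algebra $k[x,y]/(x^2,y^2)$, where $\dim_k\Ext^n(k,k)=n+1$.
\end{remark}

\section{Proof of Theorem \ref{class}}

From now on $\Lambda=R$ is a complete Gorenstein local ring with coefficient field $k$ and an isolated singularity. Then $\tau Z\cong Z[d-2]$ for $Z\in\SC$; see \cite[Chapter 3]{Y90}. We begin with the tame counterpart of Herzog's theorem \cite{He78}, which holds in every characteristic.

\begin{proposition}\label{herzog}
If $d\ge3$ and $R$ is not geometrically wild, then $R$ is regular or a hypersurface.
\end{proposition}

\begin{proof}
Let $K$ be a Cohen--Macaulay approximation of $k$. Put
$$
\mathcal E=\Ext_R^*(k,k),\qquad \widehat{\mathcal E}=\bigoplus_{n\in\Z}\SHom(K,K[n]),\qquad b_n=\dim_k\mathcal E^n .
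$$
There is a homomorphism of graded rings $\mathcal E\to\widehat{\mathcal E}$ which is bijective in degrees greater than $d$ \cite{Bu21}. Fix $n>d$ and take $U=K$, $Z=K[n]$ in Proposition \ref{count}. Then
$$
\SHom(U,\tau Z)\cong\mathcal E^{n+d-2},\qquad \delta=b_{n+d-2}-b_n .
$$
By (\ref{oneside}) we have $b_{n+d-2}-b_n\le2[K,K]$ for all $n>d$. Since $d-2\ge1$, it follows that $b_n=O(n)$.

By Gulliksen's theorem \cite{G80}, a local ring whose residue field has polynomially bounded Betti numbers is a complete intersection. If $c$ is the codimension, then $\sum b_nt^n=(1+t)^d/(1-t)^c$, so $c\le2$. It remains to exclude $c=2$.

Suppose that $c=2$. Then $b_{n+1}-b_n=2^d$ for $n\ge d$, and so
$$
\delta=(d-2)2^d\ge8 .
$$
We claim that $\alpha=\beta=1$. This contradicts Proposition \ref{count} and finishes the proof.

We must show that every $g\in\widehat{\mathcal E}^0$ acts by a scalar on $\mathcal E^j=\widehat{\mathcal E}^j$ for $j>d$, from the left and from the right. The algebra $\mathcal E$ is a free module over a central polynomial subalgebra $k[\chi_1,\chi_2]$ with $\deg\chi_i=2$; see \cite[\S10.2]{Av98}. Choose $m$ with $2m>d$. The elements $g\chi_1^m$ and $g\chi_2^m$ lie in $\mathcal E^{2m}$ and satisfy
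$$
(g\chi_1^m)\chi_2^m=(g\chi_2^m)\chi_1^m .
$$
By freeness, $g\chi_1^m$ is divisible by $\chi_1^m$ in $\mathcal E$. Thus $g\chi_1^m=\gamma\chi_1^m$ with $\gamma\in\mathcal E^0=k$. For $x\in\mathcal E^j$ we get
$$
(gx)\chi_1^m=(g\chi_1^m)x=\gamma x\chi_1^m ,
$$
and hence $gx=\gamma x$. The right action is treated in the same way.
\end{proof}

Far more is known about the ring $\widehat{\mathcal E}$ of a complete intersection; see \cite{AV07}.

We turn to hypersurfaces and take $k=\CC$. By the splitting lemma, a singular hypersurface can be written as
$$
R=S[[y_1,\dots,y_r]]/(f+y_1^2+\dots+y_r^2),\qquad f\in\n^3 ,
$$
where $(S,\n)$ is a power series ring. The number of variables of $S$ is the \emph{corank} of $R$. We write $y$ for $y_1,\dots,y_r$. If $\Sigma$ is an exterior algebra and $\xi$ is one of its generators, we use $\xi$ also for multiplication by $\xi$, and $\xi^*$ for the corresponding contraction. The following is the usual suspension of matrix factorizations \cite{Kn87}.

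\begin{lemma}\label{susp}
Let $P$ be a $\Z/2$-graded free $S$-module of finite rank, and let $\partial$ be an odd endomorphism of $P$ with $\partial^2=f$. Then there is $M\in\C$ such that $|M|\le2^r|R|\operatorname{rank}_SP$ and $\Coker\partial$ is a direct summand of $M/yM$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the exterior algebra on $\eta_1,\dots,\eta_r$, and let $\sigma$ be the parity operator of $P$. On $(S[[y]]\otimes_SP)\otimes_k\Sigma$ consider
$$
\partial'=\partial\otimes1+\sigma\otimes\sum_jy_j(\eta_j+\eta_j^*).
$$
Its square is $f+\sum y_j^2$. So $M=\Coker\partial'$ is a Cohen--Macaulay $R$-module, generated by $2^r\operatorname{rank}_SP$ elements, and $M/yM\cong(\Coker\partial)^{2^r}$.
\end{proof}

The next proof adapts constructions of \cite[\S3]{BGS87} and \cite{CL11}, with the parameters now ranging over the cubic scheme of $f$. Let $f_3$ be the cubic part of $f$, which may be zero.

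\begin{proposition}\label{cubic}
Suppose that the corank is at least four, or that it is three and $f_3$ does not define a reduced plane curve with at most nodes. Then $R$ is geometrically wild.
\end{proposition}

\begin{proof}
Write $S=k[[x_1,\dots,x_n,z]]$ and put
$$
A=k[a_1,\dots,a_n]/\bigl(f_3(a_1,\dots,a_n,1)\bigr),\qquad A_0=k[u,v]/(u^2,uv^2,v^3).
$$
After a linear change of coordinates, there is a surjection $A\to A_0$. Indeed, if the projective scheme $f_3=0$ has dimension at least two, take a smooth point of its reduction on a component of dimension at least two. The completed local ring there maps onto $k[[u,v]]$. Otherwise the scheme is a plane cubic with a point which is neither smooth nor a node. In suitable coordinates its local equation there lies in $(u^2)+(u,v)^3=(u^2,uv^2,v^3)$.

The algebra $A_0$ is wild \cite{D72}. Precisely, to each pair $b$ of $m\times m$ matrices one can attach an $A_0$-module $V_b$ of dimension $32m$, depending polynomially on $b$, such that $V_b\cong V_{b'}$ only if $b$ and $b'$ are simultaneously conjugate; see \cite[\S1]{CL11}. We regard $V_b$ as an $A$-module.

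For a finite-dimensional $A$-module $V$, put
$$
L(V)=(S/\n^2\otimes_kV)\Big/\sum_i(x_i-a_iz)(S/\n^2\otimes_kV)=V\oplus zV .
$$
This is a module over $S/\n^2=R/I$, where $I=(\n^2,y)R$. It determines $V$ up to isomorphism. Indeed $V=L(V)/zL(V)$, multiplication by $z$ is a bijection $V\to zV$, and $x_i$ acts as $a_iz$.

We show that $L(V)$ is a summand of the reduction of a Cohen--Macaulay module. Write $f$ as a combination of cubic monomials with coefficients in $S$, and substitute $x_i=(x_i-a_iz)+a_iz$ in these monomials. This gives an identity in $S[a_1,\dots,a_n]$ of the form
$$
f=\sum_{i=1}^n(x_i-a_iz)g_i+z^2h,\qquad g_i\equiv0,\quad h\equiv zf_3(a,1)\pmod{\n^2}.
$$
Let $\Sigma$ be the exterior algebra on $\xi_0,\dots,\xi_n$. On $P=S\otimes_kV\otimes_k\Sigma$ define
$$
\partial=\sum_{i=1}^n\bigl((x_i-a_iz)\xi_i+g_i\xi_i^*\bigr)+z^2\xi_0+h\xi_0^* .
$$
Then $\partial$ is odd and $\partial^2=f$. Since $f_3(a,1)$ annihilates $V$, we have
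$$
\partial\equiv\sum_{i=1}^n(x_i-a_iz)\xi_i\pmod{\n^2}.
$$
This operator is homogeneous for the degree in $\xi_0$ and for the total degree in $\xi_1,\dots,\xi_n$. So its cokernel on $P/\n^2P$ is a direct sum of bihomogeneous parts, and the part belonging to $\xi_1\wedge\dots\wedge\xi_n$ is $L(V)$. By Lemma \ref{susp}, $L(V)$ is a direct summand of $M/IM$ for some $M\in\C$ with $|M|\le C\dim_kV$, where $C$ does not depend on $V$.

Apply Lemma \ref{key} to $b\mapsto L(V_b)$. The space of pairs has dimension $2m^2$, and conjugacy classes have dimension at most $m^2$. Hence $\pa(32Cm)\ge m^2$ for all $m$.
\end{proof}

For corank two we use the theorem of Drozd--Greuel \cite{DG93} in the following form. Suppose that a reduced plane curve singularity $R_0=S/(f)$ is neither simple nor of type $T_{pq}$, that is, not defined by $x_1^p+x_2^q+\lambda x_1^2x_2^2$ with $\frac1p+\frac1q\le\frac12$. Then it is wild: there is a finitely generated $R_0$-$k\langle X,Y\rangle$-bimodule whose tensor functor sends finite-dimensional modules to Cohen--Macaulay modules and reflects isomorphism classes.

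\begin{proposition}\label{curve}
Suppose that the corank is two and that $S/(f)$ is neither simple nor of type $T_{pq}$. Then $R$ is geometrically wild.
\end{proposition}

\begin{proof}
The curve $R_0=S/(f)$ is reduced, because $R$ is an isolated singularity. The bimodule above attaches to each pair $b$ of $m\times m$ matrices a Cohen--Macaulay $R_0$-module $N_b$. It is generated by at most $Cm$ elements, with $C$ independent of $m$, and $N_b\cong N_{b'}$ only if $b$ and $b'$ are conjugate.

There is an integer $j$ such that Cohen--Macaulay $R_0$-modules which are isomorphic modulo $\n^j$ are isomorphic; see \cite[Chapter 6]{Y90} or \cite[Chapter 15]{LW12}. On a dense open set $B$ of pairs, the modules $L_b=N_b/\n^jN_b$ are the fibres of a trivial vector bundle. They are modules over $R/I$, where $I=(\n^j,y)R$.

Let $(\phi,\psi)$ be a matrix factorization of $f$ of size at most $Cm$ with $\Coker\phi=N_b$. Lemma \ref{susp}, applied to $\partial=\left(\begin{smallmatrix}0&\phi\\ \psi&0\end{smallmatrix}\right)$, shows that $L_b$ is a direct summand of $M/IM$ for some $M\in\C$ with $|M|\le C'm$. Here $C'$ is again independent of $m$. Lemma \ref{key} gives $\pa(C'm)\ge2m^2-m^2=m^2$.
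\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
The implication (1)$\Rightarrow$(2) holds because tameness gives $\pa(n)\le n$. The implication (3)$\Rightarrow$(1) follows from Theorem \ref{finite} and from \cite{DGK03}, where the hypersurfaces $T_{pqr}$ are shown to be tame.

Assume (2), and suppose that $R$ is not regular. By Proposition \ref{herzog} it is a hypersurface, and by Proposition \ref{cubic} its corank is at most three.

If the corank is at most one, then $R$ is simple of type $A$.

If the corank is two, then $S/(f)$ is simple or of type $T_{pq}$, by Proposition \ref{curve}. In the first case $R$ is simple. In the second case $r\ge1$, and completing a square shows that $R$ has type $T_{pq2}$.

If the corank is three, then $f_3$ defines a reduced plane cubic with at most nodes, by Proposition \ref{cubic}. By Arnold's classification \cite[\S\S15--16]{AGV85}, an isolated singularity $f$ in three variables with such a cubic part is of type $T_{pqr}$ with $p,q,r\ge3$. Hence so is $R$.
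\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
In finite type the group is zero \cite{AR86,Y90}. Otherwise $\C$ has uncountably many indecomposable objects. For hypersurfaces this follows from \cite{BGS87}, as an isolated hypersurface singularity of countable type is simple. For the other rings, the proof of Proposition \ref{herzog} gives $U,Z$ with $\delta>2\sqrt{\alpha\beta}$. After replacing $U,Z$ by suitable multiples, (\ref{fibre}) shows that each isomorphism class of middle terms occupies a subset of smaller dimension in the complex vector space $\Ext^1_R(Z,U)$. Countably many such subsets cannot cover it.

The AR quiver is locally finite, so it has uncountably many components $\Gamma$. Let $\rho_\Gamma(M)$ be the total rank of the indecomposable summands of $M$ lying in $\Gamma$. These functions vanish on $\AR$, and together they define a homomorphism
$$
\rho:\EX/\AR\to\bigoplus_\Gamma\Z .
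$$
If $R\notin\Gamma$ and $M\in\Gamma$, then $\rho_\Gamma$ is positive on the relation given by an exact sequence $0\to\Omega M\to R^n\to M\to0$. So the image of $\rho$ has nonzero projection to uncountably many coordinates, and therefore has uncountable rank.
\end{proof}

\end{document}
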